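\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\def\He{{H\'enon }}

\title[Rigidity of complex H\'enon maps]{Complex H\'enon maps and the rigidity of their foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(x,y)=(p(x)-ay,x)$ be a complex \He map. The forward and backward escaping sets $U^+$ and $U^-$ each carry a holomorphic foliation. M.~Lyubich and J.~Robertson showed that a topological conjugacy which respects both foliations is holomorphic or antiholomorphic on $U^+\cap U^-$, for small perturbations of hyperbolic quadratic polynomials with connected Julia sets. We prove this in every degree and for all parameters, and we do not assume that the homeomorphism is a conjugacy. As a consequence, two \He maps which are conjugate by a quasiconformal or by a uniformly continuous homeomorphism of $\C^2$ are affinely conjugate, up to complex conjugation.
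\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Much of what is known about polynomials of one variable rests on quasiconformal deformations. In two variables, the basic systems are the \He maps, since every polynomial automorphism of $\C^2$ with positive entropy is conjugate to a composition of them, by a theorem of S.~Friedland and J.~Milnor \cite{FM}. Topological deformations are again plentiful: G.~Buzzard and A.~Jenkins \cite{BJ} proved that hyperbolic \He maps are structurally stable on all of $\C^2$. It is natural to ask how much geometry such a conjugacy can preserve, and in particular whether it can be quasiconformal.

We work with the maps $f(x,y)=(p(x)-ay,x)$, where $p$ is a polynomial of degree $d\geq2$ and $a\neq0$. J.~Hubbard and R.~Oberste-Vorth \cite{HOV} showed that the sets $U^+$ and $U^-$ of points with unbounded forward and backward orbit are foliated by copies of $\C$. The two foliations $\F^+$ and $\F^-$ are tangent along a curve, the critical locus, which was studied by E.~Bedford and J.~Smillie \cite{BS5}. M.~Lyubich and J.~Robertson \cite{LR} described this curve for small perturbations of hyperbolic polynomials with connected Julia set. For quadratic maps of this kind, they deduced that a conjugacy which respects both foliations is holomorphic or antiholomorphic on $U^+\cap U^-$. To our knowledge, the question has remained open outside this perturbative region. Other rigidity theorems start from an analytic equivalence. S.~Cantat and R.~Dujardin treat holomorphic conjugacies in \cite{CD1} and, under additional assumptions, real-analytic ones in \cite{CD2}. Biholomorphisms between escaping sets are studied in \cite{BRT} and \cite{P}.

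In this article we settle the question for all \He maps. The dynamics is not needed in the hypothesis. In Theorem \ref{thm:main} we show that a homeomorphism which carries the two foliations of $f$ to those of another \He map $g$ agrees on $U^+\cap U^-$ with a linear map followed by an iterate of $g$, up to complex conjugation. Thus the topology of the pair $(\F^+,\F^-)$ determines $p$ and $a$ up to finitely many choices. In Theorem \ref{thm:qc} we deduce that a quasiconformal or uniformly continuous conjugacy exists only between affinely conjugate maps, again up to complex conjugation. In particular, \He maps have no quasiconformal deformations. We do not treat compositions of several \He maps.

Two ideas in the proof come from \cite{LR}: the critical locus is a topological invariant of the pair of foliations, and on its branches near infinity one can compare the forward and backward B\"ottcher coordinates. We use no global model of the critical locus. In Section \ref{sec:leaves} we show that the homeomorphism acts on each space of leaves by a map which commutes with vertical translations, up to a change of speed. Sections \ref{sec:critical} and \ref{sec:nondeg} produce, for every \He map, a branch of the critical locus on which the two coordinates are not affinely related. In Section \ref{sec:translations} we prove that one such branch forces the homeomorphism to be holomorphic or antiholomorphic. This step follows the pattern of the topological rigidity theorems for groups of conformal germs \cite{N}, in which invariant flows make a conjugacy analytic. In Section \ref{sec:asymptotics} we recover $p$ and $a$ from the behavior at infinity.

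\section{Preliminaries}\label{sec:prelim}

After an affine change of coordinates, the polynomial $p$ is monic and centered, that is, $p(x)=x^d+O(x^{d-2})$. All \He maps will be taken in this normal form. The inverse $f^{-1}(x,y)=(y,(p(y)-x)/a)$ is linearly conjugate to a \He map, so each statement about forward orbits has a counterpart for backward orbits.

The Green functions $G^{\pm}=\lim d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic on $\C^2$. They are pluriharmonic on $U^\pm=\{G^\pm>0\}$, and they satisfy $G^\pm\circ f=d^{\pm1}G^\pm$ and $G^\pm(z)\leq\log^+\|z\|+O(1)$; see \cite{BS1}, \cite{HOV}. We write $U=U^+\cap U^-$. For $R$ large, let
\[
V^+=\{|x|>R,\ |y|<|x|^{3/2}\},\qquad V^-=\{|y|>R,\ |x|<|y|^{3/2}\}.
\]
Then $f^{\pm1}(V^\pm)\subset V^\pm$ and $U^\pm=\bigcup_{n\geq0}f^{\mp n}(V^\pm)$. These sets are wider than the usual ones, so we recall how the B\"ottcher coordinates are built.

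\begin{lemma}[Hubbard, Oberste-Vorth \cite{HOV}]\label{lem:bottcher}
There are holomorphic functions $\varphi^\pm$ on $V^\pm$ such that $\varphi^+\circ f=(\varphi^+)^d$, $a\,\varphi^-\circ f^{-1}=(\varphi^-)^d$, and
\[
\varphi^+=x+O\big(|x|^{-1}+|y||x|^{1-d}\big),\qquad
\varphi^-=y+O\big(|y|^{-1}+|x||y|^{1-d}\big).
\]
Moreover $G^+=\log|\varphi^+|$, and $G^--\log|\varphi^-|$ is constant.
\end{lemma}
\begin{proof}
Write $f^n(x,y)=(x_n,x_{n-1})$ and set
\begin{equation}\label{eq:product}
\varphi^+=x\prod_{n\geq1}\big(x_n/x_{n-1}^d\big)^{1/d^n}.
\end{equation}
The first factor is $1+O(|x|^{-2}+|y||x|^{-d})$. The product of the others is $1+O(|x|^{-2d}+|x|^{1-d^2})$. The construction of $\varphi^-$ is the same.
\end{proof}

Since $V^+\cup V^-$ has bounded complement, the function $\max(G^+,G^-)$ is proper. By Rouch\'e's theorem, if $|\xi|$ is large and $|y|<|\xi|^{4/3}$, then the equation $\varphi^+(x,y)=\xi$ has a unique solution $x=\sigma^+(\xi,y)$, and this solution is simple. In the same way, $\varphi^-(y,v)=\eta$ has a unique solution $v=\sigma^-(\eta,y)$. The functions $\sigma^\pm$ are holomorphic, their derivatives in the first variable do not vanish, and
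\begin{equation}\label{eq:sigma}
\sigma^\pm(\xi,y)=\xi+O\big(|\xi|^{-1}+|y||\xi|^{1-d}\big).
\end{equation}

\begin{lemma}\label{lem:location}
There exists $t_0$ such that every point with $G^+\geq\max(t_0,\frac34G^-)$ lies in $V^+$, and every point with $G^-\geq\max(t_0,\frac34G^+)$ lies in $V^-$.
\end{lemma}
\begin{proof}
A point of large norm outside $V^+$ satisfies $|x|\leq|y|^{2/3}$ and lies in $V^-$. At such a point
\[
G^+=\tfrac1d\,G^+\circ f\leq\max\big(\log^+|x|,\tfrac1d\log|y|\big)+O(1)\leq\tfrac23G^-+O(1).
\]
If also $G^+\geq\frac34G^-$, then $G^+=O(1)$. The second statement is symmetric.
\end{proof}

The closed holomorphic form $\omega^\pm=2\partial G^\pm$ equals $\dd\log\varphi^\pm$ on $V^\pm$. It has no zeros on $U^\pm$, and it defines the foliation $\F^\pm$. By a \emph{local branch} $w^\pm$ we mean any locally defined holomorphic function with real part $G^\pm$, so that $\dd w^\pm=\omega^\pm$. Two points $z,z'\in U^+$ lie on the same leaf if and only if
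\begin{equation}\label{eq:leaf}
\varphi^+(f^n(z))=\varphi^+(f^n(z'))\quad\mbox{for all large }n.
\end{equation}
Indeed, a path in a leaf is mapped into $V^+$ by a high iterate. Conversely, if \eqref{eq:leaf} holds, then $f^n(z)$ and $f^n(z')$ lie on one disk $\{x=\sigma^+(\xi,y)\}$ for large $n$.

\begin{thm}[Hubbard, Oberste-Vorth \cite{HOV}]\label{thm:HOV}
Every leaf of $\F^\pm$ is biholomorphic to $\C$. Integration of $\omega^\pm$ along loops is an isomorphism from $\pi_1(U^\pm)$ onto $\Lambda=2\pi i\,\Z[1/d]$.
\end{thm}

The \emph{critical locus} is the $f$-invariant analytic set
\[
\Cr=\{z\in U\ :\ \omega^+\wedge\omega^-=0\mbox{ at }z\}.
\]
When two maps are present, we use subscripts, as in $U_f^+$ or $\Cr_g$.

\section{The action on the spaces of leaves}\label{sec:leaves}

From now on, $f(x,y)=(p(x)-ay,x)$ and $g(x,y)=(q(x)-by,x)$ are two \He maps, of degrees $d$ and $d'$.

\begin{defn}\label{def:respect}
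A homeomorphism $\phi:U_f^+\cup U_f^-\to U_g^+\cup U_g^-$ \emph{respects the foliations} if, for both signs, $\phi(U_f^\pm)=U_g^\pm$ and each leaf of $\F_f^\pm$ is mapped into a leaf of $\F_g^\pm$.
\end{defn}

Such a map sends leaves onto leaves. A leaf meets a flow box in countably many plaques, so $\phi$ is continuous for the leaf topologies, and it is open for them by invariance of domain. A leaf of $\F_g^\pm$ is connected and is a disjoint union of open images of leaves, so it is the image of a single leaf. Hence $\phi^{-1}$ also respects the foliations.

Let $\HH_T=\{\re w>T\}$ and $\HH=\HH_0$.

\begin{prop}\label{prop:A}
Suppose that $\phi$ respects the foliations. There exist homeomorphisms $A^\pm$ of $\HH$ and nonzero real numbers $\alpha^\pm$ such that
\begin{equation}\label{eq:equivariant}
A^\pm(w+it)=A^\pm(w)+i\alpha^\pm t\quad\mbox{for all }t\in\R,
\end{equation}
and such that $A^\pm\circ w^\pm\circ\phi^{-1}$ is a local branch for $g$ whenever $w^\pm$ is a local branch for $f$.
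\end{prop}
\begin{proof}
On the universal cover of $U^+$, let $w$ be a holomorphic function with real part $G^+$. It is a submersion. Its image is open, is invariant under the dense subgroup $\Lambda$ of $i\R$, and meets every vertical line of $\HH$. So the image is $\HH$.

The fibers of $w$ are the leaves of the lifted foliation. To see this, take a path between two points of a fiber and project it to $U^+$. The integral of $\omega^+$ along the projection is zero, so its endpoints satisfy \eqref{eq:leaf} and can be joined inside a leaf. The two paths form a loop with period zero, and they are homotopic by Theorem \ref{thm:HOV}.

A lift of $\phi$ therefore induces a homeomorphism $A^+$ of $\HH$, and
\[
A^+(w+\ell)=A^+(w)+\phi_*(\ell)\quad\mbox{for }\ell\in\Lambda_f.
\]
Here $\phi_*:\Lambda_f\to\Lambda_g$ is an isomorphism between subgroups of $2\pi i\,\mathbb{Q}$, so it is multiplication by a nonzero rational number $\alpha^+$. Relation \eqref{eq:equivariant} follows by density. Two local branches differ by an imaginary constant, which gives the last assertion. The proof for $A^-$ is the same.
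\end{proof}

\begin{cor}\label{cor:critical}
If $\phi$ respects the foliations, then $\phi(\Cr_f)=\Cr_g$.
\end{cor}
\begin{proof}
Near a point of $U_f$, put $W_f=(w^+,w^-)$. For suitable local branches for $g$,
\begin{equation}\label{eq:W}
W_g\circ\phi=(A^+\times A^-)\circ W_f.
\end{equation}
A holomorphic map between open subsets of $\C^2$ is locally injective exactly where its Jacobian is nonzero. Thus the critical locus is the set where $W$ fails to be locally injective, and \eqref{eq:W} shows that $\phi$ preserves it.
\end{proof}

\section{The critical locus near infinity}\label{sec:critical}

The map $f$ multiplies the ratio $G^+/G^-$ by $d^2$. It is therefore natural to consider the region
\[
D(t)=\{G^+>t,\ \ G^-\leq G^+\leq d^2G^-\}.
\]
For large $t$ it is contained in $V^+\cap f(V^-)$, by Lemma \ref{lem:location}. On $V^+\cap f(V^-)$ we write $f^{-1}(x,y)=(y,v)$, so that $x+av=p(y)$, and we set
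\[
\xi=\varphi^+(x,y),\qquad \eta=\varphi^-(y,v).
\]
Then $G^+=\log|\xi|$, and $G^--\frac1d\log|\eta|$ is constant.

\begin{lemma}\label{lem:D}
Uniformly on $D(t)$, as $t\to\infty$,
\begin{equation}\label{eq:sum}
\xi+a\eta=p(y)+o(1+|y|).
\end{equation}
For large $t$, the coordinate $y$ is bounded on $\Cr\cap D(t)$.
\end{lemma}
\begin{proof}
Since $p(y)=x+av$, on $D(t)$ we have
\[
\log|y|\leq\max(G^+/d,\,G^-)+O(1)\leq\min(G^+,\,dG^-)+O(1).
\]
So $|y|=O(\min(|\xi|,|\eta|))$, and $\min(|\xi|,|\eta|)\to\infty$ as $t\to\infty$. Near $D(t)$ we can therefore write
\begin{equation}\label{eq:E}
\sigma^+(\xi,y)+a\,\sigma^-(\eta,y)=p(y),
\end{equation}
and \eqref{eq:sum} follows from \eqref{eq:sigma}. Differentiating \eqref{eq:E} gives
\[
a\,\sigma^-_\eta\ \dd\xi\wedge\dd\eta=\big(p'(y)-\sigma^+_y-a\,\sigma^-_y\big)\,\dd\xi\wedge\dd y.
\]
The pair $(\xi,y)$ is a system of local coordinates, so $p'(y)=\sigma^+_y+a\sigma^-_y$ on $\Cr$. By \eqref{eq:sigma} and the Cauchy estimates on disks of radii $|\xi|$ and $|\eta|$, the right-hand side is $O(|\xi|^{-1}+|\eta|^{-1})$. Hence $y$ is bounded.
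\end{proof}

For $r>0$, let $B_r=\{|y|<r,\ |x|>R_r\}$, where $R_r$ is large. On $B_r$ both $G^+$ and $dG^-$ equal $\log|x|+O(1)$. So $G^+/G^-\to d$ as $x\to\infty$, and we may assume that $B_r$ lies in the interior of any given $D(t)$.

\begin{cor}\label{cor:ratio}
Suppose that $z_j\in\Cr$, that $G^+(z_j)\to\infty$, and that $G^+(z_j)/G^-(z_j)$ has a finite positive limit. Then this limit is $d^{2n+1}$ for some $n\in\Z$.
\end{cor}
\begin{proof}
After passing to a subsequence and applying a fixed iterate of $f$, the points lie in $D(t)$. By Lemma \ref{lem:D} they eventually lie in some $B_r$.
\end{proof}

\begin{lemma}\label{lem:components}
Each connected component of $U$ meets the set $\{G^+=G^-=t\}$ for all large $t$. The critical locus is an analytic curve.
\end{lemma}
\begin{proof}
Let $z\in U$, let $\ell\simeq\C$ be the leaf of $\F^+$ through $z$, and let $\ell_0$ be the component of $\ell\cap U^-$ which contains $z$. The function equal to $G^-$ on $\ell_0$ and to $0$ elsewhere is subharmonic on $\ell$. If it were bounded, it would be a positive constant. Both Green functions would then be constant on $\ell$, so $\ell$ would be bounded in $\C^2$, which contradicts Liouville's theorem.

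Thus, for any $t>\max(G^+(z),G^-(z))$, we can move inside $\ell_0$ to a point where $G^-=t$. In the same way we then move along a leaf of $\F^-$, without leaving $U$, until $G^+=t$. For large $t$ the point reached lies in $D(t-1)\cap V^-$, so $|y|$ is large there and the point is not critical. Hence $\omega^+\wedge\omega^-$ does not vanish identically on any component of $U$.
\end{proof}

\section{Non-degeneracy of the critical locus}\label{sec:nondeg}

We now compare $\xi$ and $\eta$ along $\Cr$. Fix $r$ larger than the moduli of all critical points of $p$. Near infinity in $B_r$ we use the coordinates $\tau=1/\xi$ and $y$, and we put
\[
\theta(\tau,y)=\xi+a\eta .
\]
By \eqref{eq:sum}, $\theta$ extends holomorphically across $\tau=0$, with $\theta(0,y)=p(y)$. The critical locus has equation $\theta_y=0$.

\begin{prop}[\textbf{Non-degeneracy}]\label{prop:nondeg}
For every \He map, there is a critical point $y_0$ of $p$ and a branch of the curve $\{\theta_y=0\}$ at $(0,y_0)$ on which $\theta$ does not vanish identically.
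\end{prop}
\begin{proof}
This is clear if $p$ has a nonzero critical value. Otherwise all $d-1$ critical points are roots, so $p$ has only one root and $p(x)=x^d$.

Assume that $p(x)=x^d$ and that the conclusion fails. For small $\tau$, the function $\theta(\tau,\cdot)$ has $d$ zeros and $d-1$ critical points near $0$, and each of these critical points is a zero. So it has a single zero $\gamma$ near $0$, of multiplicity $d$, and $\gamma\to0$ as $\xi\to\infty$. Set
\[
\sigma=\sigma^+(\xi,y),\qquad\tilde\sigma=-a\,\sigma^-(-\xi/a,y),\qquad F=\sigma-\tilde\sigma-y^d.
\]
Since $\eta=(\theta-\xi)/a$, Equation \eqref{eq:E} shows that $F$ is divisible by $\theta$. Therefore
\begin{equation}\label{eq:multiple}
F(\xi,\cdot)\ \mbox{vanishes to order at least $d$ at $\gamma$, for all large $\xi$.}
\end{equation}

To contradict this we expand $\sigma^\pm$. The functional equations of $\varphi^\pm$ read
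\begin{equation}\label{eq:functional}
\begin{aligned}
\sigma^+(\xi,y)^d&=ay+\sigma^+\big(\xi^d,\sigma^+(\xi,y)\big),\\
\sigma^-(\eta,y)^d&=y+a\,\sigma^-\big(\eta^d/a,\sigma^-(\eta,y)\big).
\end{aligned}
\end{equation}
For $p(x)=x^d$, the product \eqref{eq:product} gives $\sigma^+=\xi+O(|y||\xi|^{1-d}+|\xi|^{2-d^2})$. Substituting this in the right-hand side of \eqref{eq:functional}, we get for $|y|\leq|\xi|$
\begin{equation}\label{eq:first}
\sigma^+(\xi,y)=\xi+\frac{ay}{d\,\xi^{d-1}}+O\big(|y|^2|\xi|^{1-2d}+|\xi|^{2-d^2}\big).
\end{equation}
The same formula holds for $\sigma^-$, with $y$ in place of $ay$. A second substitution gives, for bounded $y$,
\begin{align*}
\sigma^+(\xi,y)^d&=\xi^d+ay+\frac{a}{d}\,\xi^{1+d-d^2}+O\big(|\xi|^{1-d^2}\big),\\
\sigma^-(\eta,y)^d&=\eta^d+y+\frac{a^d}{d}\,\eta^{1+d-d^2}+O\big(|\eta|^{1-d^2}\big).
\end{align*}
Both $\sigma$ and $\tilde\sigma$ equal $\xi(1+O(|\xi|^{-d}))$, so
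\begin{equation}\label{eq:F}
F=\frac{1+O(|\xi|^{-d})}{d\,\xi^{d-1}}\Big(k_1y+\frac{k_2}{d}\,\xi^{1+d-d^2}+O\big(|\xi|^{1-d^2}\big)\Big)-y^d,
\end{equation}
where $k_1=a-(-a)^d$ and $k_2=a-a^d(-a)^{d^2-1}$. The error terms are holomorphic in $y$ on a fixed disk, so they may be differentiated with respect to $y$.

\medskip
\noindent{\bf The case $k_1=0$.} Here $(-a)^{d^2}=a^d$ and $a^{2d}=a^2$, hence $k_2=2a$. So $F=K(1+O(|\xi|^{-d}))-y^d$, with $K=2a\,d^{-2}\xi^{2-d^2}\neq0$. The equations $F=F_y=0$ at $\gamma$ give $|\gamma|^d\asymp|K|$ and $|\gamma|^{d-1}=O(|K||\xi|^{-d})$. Then $\gamma\to\infty$, a contradiction.

\medskip
\noindent{\bf The case $k_1\neq0$, $d\geq3$.} Now $2-d^2\leq1-2d$, so
\[
F=\frac{k_1}{d}\,\xi^{1-d}y-y^d+O\big(|\xi|^{1-2d}\big).
\]
The equation $F_y=0$ at $\gamma$ gives $|\gamma|\asymp|\xi|^{-1}$. The equation $F_{yy}=0$ gives $|\gamma|^{d-2}=O(|\xi|^{1-2d})$. These two estimates are incompatible.

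\medskip
\noindent{\bf The case $d=2$.} We need one more term. From \eqref{eq:functional} and \eqref{eq:first} we get
\[
\sigma^+(\xi,y)=\xi+\frac{ay}{2\xi}+\frac{a}{4\xi^2}-\frac{a^2y^2}{8\xi^3}+O\big(|\xi|^{-7/2}\big)\quad\mbox{for }|y|\leq2|\xi|^{1/2}.
\]
By \eqref{eq:F}, the equation $F_y=0$ gives $\gamma=O(1/|\xi|)$. So we put $y=u/\xi$, with $u$ bounded, and substitute in \eqref{eq:functional} once more:
\begin{align*}
\sigma^2&=\xi^2+\frac{a(2u+1)}{2\xi}+\frac{a(au+1)}{4\xi^4}+O\big(|\xi|^{-5}\big),\\
\sigma&=\xi+\frac{2au+a}{4\xi^2}+\frac{4a-a^2-4a^2u^2}{32\,\xi^5}+O\big(|\xi|^{-6}\big).
\end{align*}
The map $(x,y)\mapsto(y/a,x/a)$ conjugates $f^{-1}$ to $(x^2-y/a,x)$. If $\sigma_*^+$ is the function $\sigma^+$ of the latter map, then $\tilde\sigma=-a^2\sigma^+_*(-\xi/a^2,y/a)$. Replacing $(a,\xi,u)$ by $(1/a,-\xi/a^2,-u/a^3)$ in the last expansion, we obtain
\[
\tilde\sigma=\xi+\frac{2a^2u-a^5}{4\xi^2}+\frac{4a^{11}-a^{10}-4a^4u^2}{32\,\xi^5}+O\big(|\xi|^{-6}\big).
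\]
Hence $\xi^2F=F_0(u)+\xi^{-3}F_1(u)+O(|\xi|^{-4})$, where
\begin{align*}
F_0(u)&=-u^2+\tfrac12(a-a^2)u+\tfrac14(a+a^5),\\
32F_1(u)&=4a(1-a^{10})-a^2(1-a^8)-4a^2(1-a^2)u^2.
\end{align*}
The critical point of $\xi^2F$ is $u_0+O(|\xi|^{-3})$, with $u_0=(a-a^2)/4$. The critical value is $F_0(u_0)+\xi^{-3}F_1(u_0)+O(|\xi|^{-4})$, so \eqref{eq:multiple} forces $F_0(u_0)=F_1(u_0)=0$.

The first equation says that $-4u_0^2=a+a^5$. In terms of $\nu=a+1/a$, it becomes $4\nu^2+\nu-10=0$. In particular $a^2\neq1$. Using this value of $u_0^2$, we find
\[
32F_1(u_0)=a^5(1-a^2)\,(4\nu^4-\nu^3-11\nu^2+2\nu+2).
\]
Finally,
\[
8(4\nu^4-\nu^3-11\nu^2+2\nu+2)=(4\nu^2+\nu-10)(8\nu^2-4\nu-1)-23\nu+6.
\]
So $\nu=6/23$, which is not a root of $4\nu^2+\nu-10$. This contradiction completes the proof.
\end{proof}

\begin{defn}\label{def:nondeg}
A holomorphic map $\Theta:\HH_T\to\HH$ is \emph{non-degenerate} if $\Theta'(w)=\lambda(e^{-w/N})$, where $N>0$ and $\lambda$ is a nonconstant holomorphic function without zeros on the disk $\{|s|<e^{-T/N}\}$.
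\end{defn}

\begin{cor}\label{cor:branch}
There exists $T>0$ such that for each $n\in\Z$ there are a holomorphic map $\Gamma_n:\HH_{d^nT}\to\Cr$ and a non-degenerate map $\Theta_n:\HH_{d^nT}\to\HH$ with
\[
G^+\circ\Gamma_n=\re w,\qquad G^-\circ\Gamma_n=\re\Theta_n .
\]
Moreover $\Theta_n(w)=d^{-n}\Theta_0(d^{-n}w)$ and $\Theta_0(w)=w/d+O(1)$, and the image of $\Gamma_0$ lies in $B_r$.
\end{cor}
\begin{proof}
Take a Puiseux parametrization $\tau=s^N$, $y=y(s)$ of the branch from Proposition \ref{prop:nondeg}. Setting $s=e^{-w/N}$ defines $\Gamma_0$, with $\xi=e^w$. Since $a\eta=-\xi(1-\tau\theta)$, we can take
\[
\Theta_0(w)=\tfrac1d\big(w+\log(1-\tau\theta)\big)+\mbox{constant}.
\]
The function $\tau\theta$ of $s$ vanishes at $0$, but not identically. So $\Theta_0$ is non-degenerate when $T$ is large. For the other indices, let $\Gamma_n(w)=f^n(\Gamma_0(d^{-n}w))$.
\end{proof}

\section{Two families of translations}\label{sec:translations}

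On the critical locus, the vertical translations in $w^+$ and in $w^-$ define two flows. A homeomorphism which respects the foliations must preserve both.

\begin{lemma}[\textbf{Rigidity lemma}]\label{lem:rigidity}
Let $A$ and $B$ be homeomorphisms of $\HH$ such that $A(w+it)=A(w)+i\alpha t$ and $B(w+it)=B(w)+i\beta t$ for all real $t$, where $\alpha,\beta\in\R$. Let $\Theta:\HH_T\to\HH$ be non-degenerate. Suppose that near each point of $\HH_T$ outside a closed discrete set $Z$ we have
\[
B\circ\Theta=\Psi\circ A,
\]
for some locally defined injective holomorphic function $\Psi$. Then $A$ is holomorphic or antiholomorphic on $\HH_T$.
\end{lemma}
\begin{proof}
We first show that $A$ is real-analytic. The function $\im\Theta'$ cannot vanish identically on a vertical line, since $\lambda$ would then be real on a circle, and hence constant. So every vertical line in $\HH_T$ contains a point $w_0\notin Z$ with $\Theta'(w_0)\notin\R$. Consider the map
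\[
\chi(s,t)=\Theta^{-1}\big(\Theta(w_0+is)+it\big),\qquad (s,t)\in\R^2\mbox{ near }0.
\]
Its partial derivatives at $0$ are $i$ and $i/\Theta'(w_0)$, so it is a real-analytic chart at $w_0$. The hypotheses give
\[
A(\chi(s,t))=\Psi^{-1}\big(\Psi(A(w_0)+i\alpha s)+i\beta t\big).
\]
Thus $A$ is real-analytic near $w_0$. By translation it is real-analytic on all of $\HH_T$.

Write $w=u+it$. The derivatives $A_w$ and $A_{\bar w}$ depend only on $u$. Suppose that neither of them vanishes identically, and choose a small disk, disjoint from $Z$, on which both are nonzero. Near the image of this disk under $\Theta$, the map $B$ is real-analytic. The chain rule relates $\mu_A=A_{\bar w}/A_w$ and $\mu_B=B_{\bar w}/B_w$ by
\[
\mu_A=(\mu_B\circ\Theta)\ \overline{\Theta'}/\Theta'.
\]
Let $k(u)$ be a branch of $\arg\mu_A$. Since $\mu_B$ is constant on vertical segments, the function $k(u)+2\arg\Theta'$ is constant along the trajectories of the vector field $\dot w=Q(w)$, where $Q=i/\Theta'$. The derivative of $\arg\Theta'$ along this field is $-\im Q'$. If $P=\re Q$, then $\im Q'=-P_t$, and we conclude that
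\[
k'(u)\,P+2P_t=0.
\]
For fixed $u$, the function $t\mapsto P(u+it)$ is real-analytic, so it satisfies this equation for all $t\in\R$. It is therefore a multiple of a real exponential. It is also periodic, so it is constant. Hence $\im Q'=0$ on an open set, and $Q'$ is constant. Since $Q$ is periodic, $Q$ itself is constant. This contradicts the non-degeneracy of $\Theta$.
\end{proof}

Let $\kappa(x,y)=(\bar x,\bar y)$, and let $\bar g=\kappa\circ g\circ\kappa$ be the \He map with conjugate coefficients. If $\phi$ respects the foliations of $f$ and $g$, then $\kappa\circ\phi$ respects those of $f$ and $\bar g$.

\begin{prop}\label{prop:holomorphic}
Suppose that $\phi$ respects the foliations. After replacing $(g,\phi)$ by $(\bar g,\kappa\circ\phi)$ if necessary, $\phi:U_f\to U_g$ is biholomorphic and
\begin{equation}\label{eq:green}
G_g^\pm\circ\phi=\alpha^\pm G_f^\pm,\quad\mbox{with }\alpha^\pm>0.
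\end{equation}
\end{prop}
\begin{proof}
Let $\Gamma_n$ and $\Theta_n$ be given by Corollary \ref{cor:branch} for $f$. The map $\phi\circ\Gamma_n$ is continuous and locally injective, and it takes values in the curve $\Cr_g$ by Corollary \ref{cor:critical}. So the preimage $Z_n$ of the singular set of $\Cr_g$ is closed and discrete. Outside $Z_n$, the map $\phi\circ\Gamma_n$ is a local homeomorphism to $\Cr_g$, by invariance of domain.

By Proposition \ref{prop:A}, there are local branches for $g$ such that
\[
w_g^+\circ\phi\circ\Gamma_n=A^+\quad\mbox{and}\quad w_g^-\circ\phi\circ\Gamma_n=A^-\circ\Theta_n.
\]
The right-hand sides are locally injective. So near the image of a point outside $Z_n$, each of $w_g^+$ and $w_g^-$ is a holomorphic coordinate on $\Cr_g$. If $\Psi$ is the change of coordinates, then
\begin{equation}\label{eq:transition}
A^-\circ\Theta_n=\Psi\circ A^+.
\end{equation}
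We apply Lemma \ref{lem:rigidity} and let $n\to-\infty$. It follows that $A^+$ is holomorphic or antiholomorphic on $\HH$. Composing $\phi$ with $\kappa$ replaces $A^\pm$ by their complex conjugates, so we may assume that $A^+$ is holomorphic.

Given $u>0$, choose $n$ so large that $u$ is a value of $\re\Theta_n$. The level set $\{\re\Theta_n=u\}$ is a curve, so it is not contained in $Z_n$. By \eqref{eq:transition}, $A^-$ is holomorphic near some point of the line $\{\re w=u\}$. By \eqref{eq:equivariant} it is then holomorphic on $\HH$.

Relation \eqref{eq:equivariant} now gives $A^\pm(w)=\alpha^\pm w+\mbox{constant}$. Since $A^\pm(\HH)=\HH$, we have $\alpha^\pm>0$ and the constants are imaginary. This proves \eqref{eq:green}. By \eqref{eq:W}, $\phi$ is holomorphic on $U_f-\Cr_f$. It is continuous and $\Cr_f$ is a curve, so it is holomorphic on $U_f$.
\end{proof}

\section{Asymptotics of the map $\phi$}\label{sec:asymptotics}

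We cannot hope to extend the holomorphy of $\phi$ by a removability argument, because the complement of $U$ may have interior points. We determine $\phi$ from its behavior at infinity instead. In this section, $\phi:U_f\to U_g$ is any biholomorphism which satisfies \eqref{eq:green}. Then $\phi^*\omega_g^\pm=\alpha^\pm\omega_f^\pm$, so $\phi(\Cr_f)=\Cr_g$. We call $\phi$ \emph{normalized} if $\alpha^+=\alpha^-=1$.

\begin{lemma}\label{lem:normalize}
We have $d=d'$, and $g^{-k}\circ\phi$ is normalized for some $k\in\Z$.
\end{lemma}
\begin{proof}
Along $\Gamma_n$, the ratio $G_f^+/G_f^-$ tends to $d^{2n+1}$. By Corollary \ref{cor:ratio} applied to $g$, the number $(\alpha^+/\alpha^-)\,d^{2n+1}$ is an odd power of $d'$ for every $n$. So $d$ is a power of $d'$. By symmetry $d=d'$, and then $\alpha^+/\alpha^-=d^{2k}$ for some $k\in\Z$. After replacing $\phi$ by $g^{-k}\circ\phi$, we have $\alpha^+=\alpha^-=\alpha$ and $\phi(D_f(t))=D_g(\alpha t)$.

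A large circle in the line $\{y=0\}$ lies in $D_f(t)$, and $\omega_f^+$ has period $2\pi i$ on it. Its image lies in $V_g^+$, where the periods of $\omega_g^+$ belong to $2\pi i\,\Z$. So $\alpha$ is an integer. By symmetry $1/\alpha$ is an integer as well, and $\alpha=1$.
\end{proof}

For $R'$ large, consider the connected open set
\[
S=\{|x|>R',\ \ |x|^{0.9}<|y|<|x|^{1.1}\}\subset V_f^+\cap V_f^-.
\]
If $\phi$ is normalized, then $\phi(S)\subset V_g^+\cap V_g^-$ by Lemma \ref{lem:location}. The holomorphic functions $(\varphi_g^\pm\circ\phi)/\varphi_f^\pm$ have constant modulus on $S$, so they are constants $c^\pm$, and $|c^+|=1$. We call
\[
L_\phi(x,y)=(c^+x,\,c^-y)
\]
the \emph{linear part} of $\phi$. Notice that $g^{-1}\circ\phi\circ f$ is again normalized.

\begin{prop}[\textbf{Linear part}]\label{prop:linear}
Let $\phi$ be normalized and let $\psi=g^{-1}\circ\phi\circ f$. There are constants $c_1,c_0,c_{-1}$ such that $L_\phi(x,y)=(c_1x,c_0y)$, $L_\psi(x,y)=(c_0x,c_{-1}y)$, and
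\[
q(c_0y)=c_1p(y),\qquad c_1=c_0^d,\qquad ac_1=bc_{-1}.
\]
In particular $g\circ L_\psi=L_\phi\circ f$.
\end{prop}
\begin{proof}
Write $\phi=(X,Y)$, $\xi'=\xi_g\circ\phi$ and $\eta'=\eta_g\circ\phi$. We have $\phi(D_f(t))=D_g(t)$. On the interior of $D_f(t)$, the functions $\xi'/\xi$ and $\eta'/\eta$ have constant modulus, so they are locally constant. The sets $B_r$ are connected and any two of them intersect. So there are constants with $\xi'=c_1\xi$ and $\eta'=c_{-1}\eta$ on every $B_r$. There,
\[
\xi'+b\eta'=c_1(\xi+a\eta)+(bc_{-1}-ac_1)\,\eta .
\]
Let the point tend to infinity along $\Gamma_0$. Both it and its image are critical, so $\xi+a\eta$ and $\xi'+b\eta'$ stay bounded by Lemma \ref{lem:D}. Hence $ac_1=bc_{-1}$. Applying \eqref{eq:sum} to both maps, we obtain
\begin{equation}\label{eq:qp}
q(Y)+o(1+|Y|)=c_1p(y)+o(1+|y|)\quad\mbox{as }G_f^+\to\infty,
\end{equation}
on the component of the interior of $D_f(t)$ which contains the sets $B_r$.

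It follows that $Y$ is bounded on $B_r$. As a function of $(1/x,y)$, it extends holomorphically across $1/x=0$. Since $r$ is arbitrary, $Y_\infty(y)=\lim_{x\to\infty}Y(x,y)$ is an entire function, and $q\circ Y_\infty=c_1p$. The polynomials $p$ and $q$ are monic, centered and of the same degree. Therefore $Y_\infty(y)=c_0y$, with $c_0^d=c_1$.

It remains to identify the linear parts. For large real $\rho$, consider the two paths
\[
x=-\rho\qquad\mbox{and}\qquad av=-\rho,
\]
both parametrized by the real variable $y\in[0,\rho^{0.95}]$. On the first path $|v|\asymp\rho+y^d$, and on the second $|x|\asymp\rho+y^d$. Both paths lie in $V_f^+\cap f(V_f^-)$. On them, $G_f^+/G_f^-$ stays between $1/0.95-o(1)$ and $0.95\,d^2+o(1)$. So they lie in the interior of $D_f(t)$, and they start in $B_r$. Thus $\xi'=c_1\xi$, $\eta'=c_{-1}\eta$ and \eqref{eq:qp} hold along both.

Fix a large $r$. By \eqref{eq:qp}, $(Y/y)^d$ is close to $c_1$ on the part of each path where $y\geq r$. By continuity, $Y/y$ stays close to one and the same $d$-th root of $c_1$. At $y=r$ we see that this root is $c_0$. Hence $Y/y\to c_0$ at the endpoints of both paths, as $\rho\to\infty$.

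The endpoint of the first path lies in $S$. Since $\varphi_f^-\sim y$ and $\varphi_g^-\circ\phi\sim Y$ there, we get $L_\phi(x,y)=(c_1x,c_0y)$. The endpoint of the second path is $f(y,v)$, where $(y,v)=(\rho^{0.95},-\rho/a)\in S$. The first coordinate of $\psi(y,v)$ is $Y$, and $\varphi_g^-(\psi(y,v))=\eta'=c_{-1}\varphi_f^-(y,v)$. So $L_\psi(x,y)=(c_0x,c_{-1}y)$. Finally,
\[
g(c_0x,c_{-1}y)=\big(c_1p(x)-ac_1y,\ c_0x\big)=L_\phi(f(x,y)).\qedhere
\]
\end{proof}

\section{Main results}\label{sec:results}

We can now describe every homeomorphism which respects the foliations.

\begin{thm}\label{thm:main}
Let $f(x,y)=(p(x)-ay,x)$ and $g(x,y)=(q(x)-by,x)$ be \He maps, with $p$ and $q$ monic and centered. Let $\phi:U_f^+\cup U_f^-\to U_g^+\cup U_g^-$ be a homeomorphism which respects the foliations. After replacing $(g,\phi)$ by $(\bar g,\kappa\circ\phi)$ if necessary, the following hold.
\begin{itemize}
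\item[(a)] The polynomials have the same degree $d$, and there exists $c\in\C$ such that
\[
c^{(d-1)(d^2-1)}=1,\qquad q(cy)=c^dp(y),\qquad b=c^{d^2-1}a.
\]
\item[(b)] There exists $k\in\Z$ such that $\phi(x,y)=g^k(c^dx,cy)$ on $U_f^+\cap U_f^-$.
\end{itemize}
\end{thm}
\begin{proof}
By Proposition \ref{prop:holomorphic} and Lemma \ref{lem:normalize}, the degrees agree and we may assume that $\phi:U_f\to U_g$ is a normalized biholomorphism. Then so is $g^n\circ\phi\circ f^{-n}$ for every $n\in\Z$. Let $L_n$ be its linear part and let $L=L_0$. By Proposition \ref{prop:linear} we can write $L_n(x,y)=(c_{n+1}x,c_ny)$, where
\[
|c_n|=1,\qquad c_{n+1}=c_n^d,\qquad ac_{n+1}=bc_{n-1},\qquad g^n\circ L=L_n\circ f^n.
\]
Put $c=c_0$. Then $q(cy)=c^dp(y)$. The relations for $n=1$ and $n=2$ give $b/a=c^{d^2-1}=c^{d(d^2-1)}$. This proves (a).

The maps $L_n$ are isometries, so $G_g^\pm\circ L=G_f^\pm$ by the definition of the Green functions. The functions $(\varphi_g^\pm\circ L)/\varphi_f^\pm$ are therefore constant on $S$. Their limits at infinity are $c_1$ and $c_0$. Hence
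\[
\varphi_g^\pm(\phi(z))=\varphi_g^\pm(L(z))\quad\mbox{for }z\in S.
\]
Let $z\in S$ have large norm, and use the coordinates $(\log x,\log y)$ near $L(z)$. By Lemma \ref{lem:bottcher}, the distance from $\phi(z)$ to $L(z)$ in these coordinates is $o(1)$. On the ball of radius $2$ around $L(z)$, the map $(\log\varphi_g^+,\log\varphi_g^-)$ differs from the identity by $o(1)$, so it is injective on the ball of radius $1$. It follows that $\phi(z)=L(z)$.

By Lemma \ref{lem:location}, the set $\{G_f^+=G_f^-=t\}$ lies in this part of $S$ when $t$ is large. By Lemma \ref{lem:components}, every component of $U_f$ meets this set. The identity principle gives $\phi=L$ on $U_f$, which proves (b).
\end{proof}

The rigidity theorem of \cite{LR} therefore holds throughout the \He family, in every degree.

\begin{cor}\label{cor:conjugacy}
In Theorem \ref{thm:main}, suppose in addition that $\phi\circ f=g\circ\phi$. Then $c^{d-1}=1$, and the map $(x,y)\mapsto(cx,cy)$ conjugates $f$ to $g$ on $\C^2$. If $d=2$, then $f=g$ and $\phi=f^k$ on $U^+\cap U^-$.
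\end{cor}
\begin{proof}
By part (b), $L\circ f=g\circ L$ on the invariant open set $U_f$, and hence on $\C^2$. Comparing the second coordinates gives $c=c^d$.
\end{proof}

\begin{remark}
By continuity, the formula in part (b) holds on the closure of $U_f$ in the domain of $\phi$. It need not hold elsewhere. If $f$ has an attracting basin, take a flow box of $\F^-$ inside it. Any homeomorphism which is supported in this box and preserves its plaques respects the foliations.
\end{remark}

\section{Extension to quasiconformal conjugacies}\label{sec:qc}

The leaves can be recognized from the Euclidean metric and the dynamics alone. For this reason, a conjugacy with some metric control at infinity respects the foliations automatically.

\begin{lemma}\label{lem:metric}
For $z,z'\in U^+$, the following are equivalent:
\begin{itemize}
\item[(a)] $z$ and $z'$ lie on the same leaf of $\F^+$;
\item[(b)] $\|f^n(z)-f^n(z')\|\to0$ as $n\to\infty$;
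\item[(c)] $\|f^n(z)-f^n(z')\|\big/\|f^n(z)\|\to0$ as $n\to\infty$.
\end{itemize}
The same is true for $\F^-$ and $f^{-1}$.
\end{lemma}
\begin{proof}
Write $f^n(z)=(x_n,x_{n-1})$ and $\xi_n=\varphi^+(f^n(z))$, and use primes for $z'$. Since $|x_{n-1}|\sim|x_n|^{1/d}$, Lemma \ref{lem:bottcher} gives $x_n-\xi_n\to0$. So (a) implies (b), by \eqref{eq:leaf}. Clearly (b) implies (c).

Assume (c). Since $\|f^n(z)\|\sim|x_n|$, the numbers $u_n=\xi_n'/\xi_n$ tend to $1$. They satisfy $u_{n+1}=u_n^d$, and $1$ is a repelling fixed point of $u\mapsto u^d$. So $u_n=1$ for large $n$, and (a) follows from \eqref{eq:leaf}.
\end{proof}

\begin{thm}\label{thm:qc}
Let $f$ and $g$ be \He maps in normal form, and let $\phi$ be a homeomorphism of $\C^2=\R^4$ such that $\phi\circ f=g\circ\phi$. Suppose that $\phi$ is quasiconformal, or that it is uniformly continuous. Then $f$ is linearly conjugate to $g$ or to $\bar g$. On the closure of $U_f^+\cap U_f^-$, either $\phi$ or $\kappa\circ\phi$ coincides with a polynomial automorphism.
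\end{thm}
\begin{proof}
A homeomorphism of $\C^2$ preserves bounded sets, so $\phi(U_f^\pm)=U_g^\pm$. If $\phi$ is uniformly continuous, it preserves condition (b) of Lemma \ref{lem:metric}.

A quasiconformal homeomorphism of $\R^4$ is quasisymmetric \cite[Theorem 11.14]{H}. This means that there is a homeomorphism $h$ of $[0,\infty)$ such that
\[
\frac{\|\phi(z_1)-\phi(z_2)\|}{\|\phi(z_1)-\phi(z_3)\|}\leq h\left(\frac{\|z_1-z_2\|}{\|z_1-z_3\|}\right)\quad\mbox{whenever }z_1\neq z_3.
\]
Taking $z_1=f^{\pm n}(z)$, $z_2=f^{\pm n}(z')$ and $z_3=0$, we see that $\phi$ preserves condition (c).

In both cases $\phi$ maps leaves into leaves, so it respects the foliations. The result follows from Theorem \ref{thm:main} and Corollary \ref{cor:conjugacy}.
\end{proof}

In particular, the quadratic maps $(x^2+c-ay,x)$ and $(x^2+c'-a'y,x)$ are quasiconformally conjugate if and only if $(c',a')$ equals $(c,a)$ or $(\bar c,\bar a)$. Apart from these trivial cases, the conjugacies between nearby hyperbolic maps which are provided by \cite{BJ} cannot be chosen quasiconformal, or even uniformly continuous.

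\end{document}
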